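\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand\bfb{{\mathbf{B}}}
\newcommand\bfe{{\mathbf{E}}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}

\title[Elementary operators with nilpotent symbols]{Elementary operators with nilpotent symbols and simple nil algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We investigate elementary operators whose symbols lie in an algebra of
nilpotent operators. We prove that there is a simple algebra $\cl S$ of
nilpotent operators on a separable Hilbert space. If
$X_1,\dots,X_n\in\cl S$ are linearly independent and
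$Y_1,\dots,Y_n\in\cl S$ are arbitrary, then some elementary operator with
symbols in $\cl S$ maps each $X_j$ to $Y_j$. The construction works over
every field. It gives a simple nil algebra of countable dimension which
remains nil when tensored with matrices over any commutative algebra. This
solves the problem of the existence of simple nil algebras over uncountable
fields; the case of countable fields is due to Smoktunowicz.
\end{abstract}
\maketitle

\section*{introduction}

Let $\cl A$ be an associative algebra, not necessarily unital. For
$a,b\in\cl A$, the two-sided multiplication $x\mapsto axb$ is written
$M_{a,b}$. The finite sums $\Phi=\sum_{i=1}^m M_{a_i,b_i}$ are the
{\it elementary operators} on $\cl A$, and the $a_i,b_i$ are {\it symbols}
of $\Phi$. A non-zero algebra is simple exactly when its elementary
operators act transitively, that is, when they can send each non-zero
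element to every element.

Much of the theory says that an elementary operator is as small as its
symbols. Fong and Sourour \cite{fs} proved that the compact elementary
operators on $\bfb(\cl H)$ are those which admit compact symbols, and
Mathieu \cite{m} and Timoney \cite{ti} carried this over to $C^*$-algebras.
Anoussis, Felouzis and Todorov \cite{aft} found the quantitative form: the
$s$-numbers of an elementary operator on $\bfb(\cl H)$ lie in a given
tensor stable Calkin space if and only if its symbols can be chosen with
singular numbers in that space. Spectral smallness is inherited as well.
By a theorem of Shulman \cite{sh}, an elementary operator with symbols in
an algebra of compact quasinilpotent operators is quasinilpotent.

All these results depend on the decay of $s$-numbers. Without it,
nilpotency is a less rigid property. Guinand \cite{gu} found a semigroup of
nilpotent operators whose span contains an operator which is not
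quasinilpotent, and Hadwin, Nordgren, Radjabalipour, Radjavi and Rosenthal
\cite{hn} found an algebra of nilpotent operators with semisimple norm
closure. We ask whether inheritance can fail completely: can the elementary
operators on an algebra of nilpotent operators act transitively?

This leads to an old problem of ring theory. Levitzki, Jacobson and
Kaplansky asked whether a simple ring can be nil (see \cite{ka},
\cite{sm}). S\k{a}siada constructed a simple Jacobson radical ring
\cite{sc}, and Smoktunowicz \cite{sm} constructed a simple nil algebra over
every countable field. Her construction enumerates the elements of an
algebra and so does not apply over $\bb C$. The corresponding question for
uncountable fields (see \cite{icm}) has, to our knowledge, remained open.
The two cases are different in nature. Over an uncountable field, the
elements of a finite-dimensional subspace of a nil algebra have bounded
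index of nilpotency \cite{am}, so they must be treated all at once.

Here we construct a simple nil algebra over every field. Over $\bb C$ it
consists of bounded operators on a Hilbert space. It is the smallest
non-zero ideal of a nil algebra in which there is a relation
\begin{equation}\label{rel}
L=\sum_{i=1}^{5}C_i\,L\,B\,L\,A_i,\qquad L\neq 0.
\end{equation}
The idea of obtaining simplicity from an element which lies in the square
of the ideal it generates is S\k{a}siada's.

Relation (\ref{rel}) expresses $L$ through two copies of itself, so its
iteration is recorded by a binary tree. Our operators move forward around
such a tree, and each piece of the tree carries its own tensor factor. A
walk which gets far down the tree crosses many pieces, and its first action
on each of them is a map of small rank. These ranks multiply, whereas the
number of monomials in the coefficients of an element grows only
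polynomially with the depth. Hence the total contribution of such walks
vanishes on a subspace of small codimension, and we compress to this
subspace. Playing polynomial against exponential growth is the idea behind
Golod's nil algebras \cite{go}. The ordered tree was suggested by
Dubrovin's nearly simple chain domains \cite{du}, and the passage to the
limit resembles the construction of triangular limit algebras \cite{po}.

Section \ref{prel} contains two standard algebraic lemmas.

In Section \ref{blocks} we introduce blocks, which are finite trees of
vector spaces, and prove the rank estimate (Theorem \ref{compress}).

In Section \ref{nil} we assemble the blocks into an infinite tree and
obtain a nil algebra $\cl N$ (Theorem \ref{thnil}).

In Section \ref{simple} we show that $\cl N$ has a smallest non-zero ideal,
which is the required simple nil algebra (Theorem \ref{main}).

In Section \ref{hilbert} we represent this algebra on Hilbert space and
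draw conclusions for elementary operators, tensor products and Lie
algebras. We also point out that no such example can contain a non-zero
operator whose singular numbers tend to zero.

\section{nil algebras and minimal ideals}\label{prel}

Throughout the paper $\bb F$ is an arbitrary field. Vector spaces, algebras
and tensor products are taken over $\bb F$, ideals are two-sided, and $I$
denotes an identity map. A product of subsets of an algebra means the set
of finite sums of products of their elements.

An algebra $\cl A$ is {\it simple} if $\cl A^2\neq 0$ and its only ideals
are $0$ and $\cl A$. It is {\it nil} if all its elements are nilpotent. We
call it {\it absolutely nil} if $\cl A\otimes M_n(\Lambda)$ is nil for
every $n$ and every commutative unital algebra $\Lambda$.

\begin{lemma}\label{heart}
Let $\cl S$ be an ideal of an algebra $\cl N$. Suppose that $\cl S^2\neq0$
and that $\cl S$ is contained in every non-zero ideal of $\cl N$. Then
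$\cl Sr\cl S=\cl S$ for every non-zero $r\in\cl S$. In particular, $\cl S$
is simple, both as an algebra and as a ring.
\end{lemma}
\begin{proof}
Since $\cl S^2$ is a non-zero ideal of $\cl N$, it equals $\cl S$. The
ideal $\cl J$ of $\cl N$ generated by $r$ also equals $\cl S$. Hence
$\cl S=\cl S^3=\cl S\cl J\cl S\subseteq\cl Sr\cl S$.
\end{proof}

The next lemma is the usual linearization by matrices.

\begin{lemma}\label{linear}
Let $\cl U_0\subseteq\cl U_1\subseteq\cdots$ be subspaces whose union
generates the algebra $\cl N$. Suppose that, for every $k$ and every
commutative unital algebra $\Lambda$, all elements of
$\cl U_k\otimes M_{k+1}(\Lambda)$ are nilpotent. Then $\cl N$ is absolutely
nil.
\end{lemma}
\begin{proof}
Let $r\in\cl N\otimes M_n(\Lambda)$. Write
$r=\sum_{1\leq|w|\leq d}g_w\otimes C_w$, where $w$ runs over words in
$1,\dots,q$, the element $g_w$ is the corresponding product of elements
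$g_1,\dots,g_q\in\cl U_k$, and $C_w\in M_n(\Lambda)$. Let $\Omega$ be the
set of words of length less than $d$, including the empty word
$\emptyset$, and let $e_{w,w'}$ be matrix units indexed by $\Omega$. With
an indeterminate $\lambda$, set
$$
Z=\sum_{|w|<d-1}\sum_{i=1}^q g_i\otimes I\otimes e_{w,wi}
+\lambda\sum_{|w|<d}\sum_{i=1}^q g_i\otimes C_{wi}\otimes e_{w,\emptyset}.
$$
We may increase $k$ so that $k+1\geq n|\Omega|$. The hypothesis, applied
to $\Lambda[\lambda]$, gives $N_0$ such that $Z^N=0$ for $N\geq N_0$. The
coefficient of $\lambda^j$ in the $(\emptyset,\emptyset)$ entry of $Z^N$ is
$$
\sum_{|w_1|+\cdots+|w_j|=N}g_{w_1}\cdots g_{w_j}\otimes
C_{w_1}\cdots C_{w_j}.
$$
Taking $j=N_0$ and summing over $N\geq N_0$ we obtain $r^{N_0}=0$.
\end{proof}

\section{blocks and stacks}\label{blocks}

This section is entirely finite-dimensional.

Let $T_h$ be the binary tree of words of length at most $h$ in the letters
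$0,1$. The empty word $\emptyset$ is the {\it root}, the words of length
$h$ are the {\it leaves}, and the other vertices are {\it inner}. The
{\it descendants} of $v$ are the vertices having $v$ as a prefix, including
$v$ itself.

To each vertex $v$ we attach two {\it states} $v^-$ and $v^+$. The states
are totally ordered by the following rule: $v^-$ precedes the states of the
descendants of $v0$, these precede the states of the descendants of $v1$,
and these precede $v^+$. Thus the states of the descendants of $v$ form the
interval $[v^-,v^+]$. The tree $T_h$ has fewer than $2^{h+2}$ states.

If $a=u^{\pm}$ and $s$ is a word, we write $sa=(su)^{\pm}$. A space or map
indexed by a state is the one indexed by its vertex. Words such as ``leaf''
and ``inner'' are applied to states in the same way.

\begin{definition}
A {\it block} of height $h\geq1$ is a family $\bfe=(E_v)_{v\in T_h}$ of
non-zero finite-dimensional vector spaces. We set
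$$
\rho(\bfe)=\max_{|u|=h}\frac{\dim E_u}{\dim E_\emptyset},\qquad
\theta(\bfe)=4^h\rho(\bfe),\qquad
\cl U(\bfe)=\bigoplus_{a<b}\Hom(E_a,E_b),
$$
where the sum is over pairs of states. An element of the summand indexed by
$(a,b)$ is called an {\it arrow} from $a$ to $b$.
\end{definition}

Fix a block $\bfe$ of height $h$ and an integer $\ell\geq3$. A {\it site}
is a word whose length is one of $0,h,\dots,(\ell-1)h$. Let $\Sigma$ be the
set of sites. The tree $T_{\ell h}$ is covered by the copies $sT_h$,
$s\in\Sigma$, of $T_h$.

For $v\in T_{\ell h}$ and $s\in\Sigma$ define $v/s\in T_h$ as follows. If
$v=sw$, then $v/s$ consists of the first $\min\{|w|,h\}$ letters of $w$. If
$s$ is not a prefix of $v$, then $v/s=\emptyset$. The {\it stack} of $\ell$
layers of $\bfe$ is the block of height $\ell h$ with spaces
$$
\widetilde E_v=\bigotimes_{s\in\Sigma}E_{v/s}.
$$
If $s,s'$ are distinct sites, then $(su)/s'$ does not depend on
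$u\in T_h$. Therefore
\begin{equation}\label{factor}
\widetilde E_{su}=E_u\otimes W_s\quad(u\in T_h),\qquad
\text{where } W_s=\bigotimes_{s'\neq s}E_{s/s'}.
\end{equation}
Exactly $\ell$ sites are prefixes of a given leaf $v$ of $T_{\ell h}$, and
so
\begin{equation}\label{ratio}
\dim\widetilde E_v\leq\rho(\bfe)^\ell\dim\widetilde E_\emptyset
\qquad(|v|=\ell h).
\end{equation}

\begin{notation}\label{not}\rm
Fix $D\geq1$ and a basis $f_1,\dots,f_q$ of $\cl U(\bfe)$. Let
$X_1,\dots,X_q$ be $D\times D$ matrices whose entries are independent
commuting indeterminates, and let $\Lambda_0$ be the polynomial algebra in
these $\nu=qD^2$ indeterminates. We call
$$
Z=\sum_{i=1}^q f_i\otimes X_i\in\cl U(\bfe)\otimes M_D(\Lambda_0)
$$
the {\it generic element of size $D$}, and denote its components by
$$
Z_{ba}\in\Hom(E_a,E_b)\otimes M_D(\Lambda_0),\qquad a<b.
$$
We regard them as $D\times D$ matrices of polynomials whose coefficients
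are linear maps.

A {\it step at the site} $s$ is a triple $(s,a,b)$, where $a<b$ are states
of $T_h$. It leads from $sa$ to $sb$. Its {\it weight} is
$Z_{ba}\otimes I_{W_s}$, in the decomposition (\ref{factor}). A {\it walk}
is a finite sequence of steps, each starting where the previous one ends.
Its weight is the product of the weights of its steps, with later steps on
the left. The states of a walk are strictly increasing.

A {\it passage} is a non-empty walk all of whose intermediate states are
inner states of $T_{\ell h}$. We let $P_{c'c}$ be the sum of the weights of
all passages from $c$ to $c'$.
\end{notation}

\begin{lemma}\label{walk}
Let $c$ be a leaf state of $T_{\ell h}$, and let $s_j$ be the prefix of
length $jh$ of its vertex. Let $\sigma$ be a walk from $\emptyset^-$ to
$c$, and let $1\leq j\leq\ell-2$.
\begin{enumerate}
\item The walk $\sigma$ visits $s_j^-$, and it makes no step at the site
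$s_j$ before this visit.
\item It later visits a state $s_ju^-$ with $|u|=h$. The part $\beta_j$ of
$\sigma$ from $s_j^-$ to the first such state consists of steps at the
site $s_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $1\leq i\leq\ell-1$. Suppose that a step at a site $s$ has an end in
the open interval $(s_i^-,s_i^+)$. That end has depth greater than $ih$, so
$|s|\geq ih$ and $s$ is a descendant of $s_i$. Hence both ends of the step
lie in $[s_i^-,s_i^+]$.

The walk $\sigma$ starts before $s_i^-$ and ends in the open interval.
Its last state before it enters this interval must therefore be $s_i^-$.
Steps at the site $s_i$ start at states not smaller than $s_i^-$, so none
of them occurs earlier. This proves (1). Taking $i=j+1$ we also get the
first assertion of (2).

The first step of $\beta_j$ starts at $s_j^-$ and ends in
$(s_j^-,s_j^+)$, so it is at the site $s_j$. Suppose that $\beta_j$ has so
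far made steps only at this site and has not ended. Its current state is
then either an inner state of $s_jT_h$, or a state $s_ju^+$ with $|u|=h$.
An inner state of $s_jT_h$ belongs to no other copy $sT_h$. The state
$s_ju^+$ belongs also to the copy $s_juT_h$, but it is the last state of
that copy. In both cases the next step is at the site $s_j$.
\end{proof}

We now show that, after a small compression at the root, the passages
between the root and the leaves contribute nothing.

\begin{theorem}\label{compress}
Suppose that $D^2\theta(\bfe)<1$. For every sufficiently large $\ell$ there
are a subspace $G\subseteq\widetilde E_\emptyset$ with
$\dim G\geq\frac12\dim\widetilde E_\emptyset$ and a projection $p$ of
$\widetilde E_\emptyset$ onto $G$ such that
$$
P_{c,\emptyset^-}|_G=0\qquad\text{and}\qquad p\,P_{\emptyset^+,c}=0
$$
for every leaf state $c$ of $T_{\ell h}$. If $\bb F=\bb C$ and the $E_v$
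are Hilbert spaces, then $p$ can be chosen orthogonal.
\end{theorem}
\begin{proof}
For a leaf $u$ of $T_h$, let $\cl C_u$ be the set of chains of states
$$
\emptyset^-=a_0<a_1<\cdots<a_n=u^-
$$
of $T_h$ in which $a_n$ is the only term of the form $w^-$ with $w$ a leaf.
Set
$$
F_u=\sum_{\cl C_u}Z_{a_na_{n-1}}\cdots Z_{a_1a_0}
\in\Hom(E_\emptyset,E_u)\otimes M_D(\Lambda_0).
$$
The matrix entries $F_u^{\mu\mu'}$ are polynomials of degree less than
$2^{h+2}$.

Fix a leaf state $c$, let the $s_j$ be as in Lemma \ref{walk}, and write
$m=\ell-2$. By that lemma, a passage from $\emptyset^-$ to $c$ splits
uniquely into consecutive parts
$$
\alpha_0,\ \beta_1,\ \alpha_1,\ \dots,\ \beta_m,\ \alpha_m,
$$
where $\beta_j$ is the copy at the site $s_j$ of a chain in some
$\cl C_{u_j}$, and the $\alpha_j$ may be empty. All vertices of $s_jT_h$
are inner vertices of $T_{\ell h}$. Hence, if we replace $\beta_j$ by the
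copy of any other chain in $\cl C_{u_j}$, we obtain another passage to $c$
with the same $\alpha_0,\dots,\alpha_m$ and $u_1,\dots,u_m$.

Grouping the passages according to these data, we see that
$P_{c,\emptyset^-}$ is a sum of products
$$
R_m\,(F_{u_m}\otimes I)\,R_{m-1}\cdots R_1\,(F_{u_1}\otimes I)\,R_0.
$$
Here $R_j$ is the weight of $\alpha_j$, and $F_{u_j}$ acts on the tensor
factor indexed by $s_j$.

Expand these products in terms of matrix entries. An entry of the weight
of a step acts only on the tensor factor indexed by its site. As
$\Lambda_0$ is commutative, entries belonging to different sites can be
interchanged. By Lemma \ref{walk}(1), nothing acts on the factor $s_j$
before $F_{u_j}$ does. Consequently, every entry of $P_{c,\emptyset^-}$ is
a sum of terms $R\circ\Psi$, where $R$ is a polynomial with linear maps as
coefficients and
\begin{equation}\label{test}
\Psi=F_{u_1}^{\mu_1\mu_1'}\otimes\cdots\otimes
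F_{u_m}^{\mu_m\mu_m'}\otimes I .
\end{equation}
In (\ref{test}) the first $m$ factors act at the sites $s_1,\dots,s_m$ of
$\widetilde E_\emptyset$, and the identity acts at all other sites.

We count the expressions (\ref{test}), allowing $c$ to vary. There are
$2^{hm}$ choices for $(s_1,\dots,s_m)$, $2^{hm}$ choices for
$(u_1,\dots,u_m)$, and $D^{2m}$ choices for the matrix indices. Each $\Psi$
is a polynomial of degree less than $2^{h+2}m$ in $\nu$ variables, so it
has at most $(2^{h+2}m)^\nu$ non-zero coefficients. Each coefficient is a
linear map from $\widetilde E_\emptyset$ into a space of dimension at most
$\rho(\bfe)^m\dim\widetilde E_\emptyset$.

Let $N$ be the intersection of the kernels of all these coefficients. Then
$P_{c,\emptyset^-}|_N=0$ for every leaf state $c$, and
$$
\operatorname{codim}N\leq\varepsilon_m\dim\widetilde E_\emptyset,\qquad
\text{where }\varepsilon_m=\bigl(D^2\theta(\bfe)\bigr)^m(2^{h+2}m)^\nu.
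$$

Passages from $c$ to $\emptyset^+$ are treated in the same way, with the
order reversed. The proof of Lemma \ref{walk} shows that such a passage
visits $s_j^+$ and makes no step at the site $s_j$ afterwards. It also
shows that the part from the last visited state $s_ju^+$ with $|u|=h$ to
$s_j^+$ consists of steps at the site $s_j$. Summing over these parts we
obtain elements
$$
F'_u\in\Hom(E_u,E_\emptyset)\otimes M_D(\Lambda_0),
$$
and every entry of $P_{\emptyset^+,c}$ is a sum of terms $\Psi'\circ R$,
where $\Psi'$ is formed from the $F'_u$ as in (\ref{test}). Each
coefficient of $\Psi'$ maps a space of dimension at most
$\rho(\bfe)^m\dim\widetilde E_\emptyset$ into $\widetilde E_\emptyset$.
Let $V$ be the sum of the ranges of all these coefficients. The same count
gives $\dim V\leq\varepsilon_m\dim\widetilde E_\emptyset$, and all
coefficients of $P_{\emptyset^+,c}$ have range in $V$.

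Since $h$ and $\nu$ do not depend on $m$, we have $\varepsilon_m\leq\frac14$
for large $m$. Let $G$ be a complement of $N\cap V$ in $N$. Then
$\dim G\geq\frac12\dim\widetilde E_\emptyset$ and $G\cap V=0$, so there is
a projection $p$ onto $G$ which annihilates $V$. In the Hilbert space case
take instead $G=N\cap V^\perp$ and the orthogonal projection.
\end{proof}

\section{a nil algebra acting on a tree}\label{nil}

We apply Theorem \ref{compress} repeatedly to obtain blocks $\bfe^k$ of
heights $h_k$, $k\geq0$, such that
\begin{equation}\label{ind}
(k+1)^2\,\theta(\bfe^k)<1.
\end{equation}
The first block has height $h_0=1$ and spaces
$$
E^0_\emptyset=\bb F^5,\qquad E^0_0=E^0_1=\bb F,
$$
so that $\theta(\bfe^0)=\frac45$.

Given $\bfe^k$, apply Theorem \ref{compress} with $D=k+1$, choosing
$\ell=\ell_k\geq3$ so large that also
$2(k+2)^2\theta(\bfe^k)^{\ell_k}<1$. Denote the resulting sites and spaces
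by $\Sigma_k$, $\widetilde E^k_v$, $W^k_s$ and $G_k$. Set
$h_{k+1}=\ell_kh_k$ and
$$
E^{k+1}_\emptyset=G_k,\qquad E^{k+1}_v=\widetilde E^k_v\quad
(v\neq\emptyset).
$$
By (\ref{ratio}), $\theta(\bfe^{k+1})\leq2\theta(\bfe^k)^{\ell_k}$, so
(\ref{ind}) holds for $k+1$. Let
$$
j^k_v:E^{k+1}_v\rightarrow\widetilde E^k_v,\qquad
p^k_v:\widetilde E^k_v\rightarrow E^{k+1}_v
$$
be the identity maps if $v\neq\emptyset$. If $v=\emptyset$, let them be the
inclusion and the projection given by Theorem \ref{compress}.

\medskip

Next we form the infinite tree. Let $z_k\in\Sigma_k$ be the word consisting
of $h_k$ zeros. Embed $T_{h_k}$ into $T_{h_{k+1}}$ by $u\mapsto z_ku$, and
let $T$ be the union of these trees. Let $t_k\in T$ be the root of
$T_{h_k}$; thus $t_k=t_{k+1}z_k$. Since $\ell_k\geq3$, all vertices of
$t_kT_{h_k}$ are inner vertices of $t_{k+1}T_{h_{k+1}}$. Hence every vertex
of $T$ has a parent and two children, and every finite subset of $T$
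consists of inner vertices of $t_KT_{h_K}$ for all large $K$. The
embeddings preserve the order of states, so the states of $T$ are totally
ordered.

Assign an integer depth to each vertex of $T$, increasing by one from
parent to child. A vertex $t$ is a {\it $k$-vertex} if its depth differs
from that of $t_k$ by a multiple of $h_k$. In that case we call $tT_{h_k}$
a {\it $k$-cell}. Every vertex is a $0$-vertex. Each $k$-vertex is uniquely
of the form $ts$, where $t$ is a $(k+1)$-vertex and $s\in\Sigma_k$. An
inner vertex of a $k$-cell lies in no other $k$-cell.

Choose non-zero vectors $w_i\in W^i_{z_i}$. Let $Y_k$ be the direct limit,
as $n\rightarrow\infty$, of the spaces
$W^k_{z_k}\otimes\cdots\otimes W^n_{z_n}$ under the maps
$\xi\mapsto\xi\otimes w_{n+1}$. We attach a space to every vertex of $T$ by
setting
$$
H_{t_ku}=E^k_u\otimes Y_k\qquad(u\in T_{h_k}).
$$
This does not depend on $k$, because $Y_k=W^k_{z_k}\otimes Y_{k+1}$ and,
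by (\ref{factor}), $E^{k+1}_{z_ku}=E^k_u\otimes W^k_{z_k}$. The other cells
have similar decompositions, up to a compression at the root.

\begin{lemma}\label{chart}
For every $k$ and every $k$-vertex $t$ there are a space $Y^k_t$ and linear
maps
$$
\iota^k_{t,u}:H_{tu}\rightarrow E^k_u\otimes Y^k_t,\qquad
\pi^k_{t,u}:E^k_u\otimes Y^k_t\rightarrow H_{tu}\qquad(u\in T_{h_k})
$$
with the following properties.
\begin{enumerate}
\item $\pi^k_{t,u}\iota^k_{t,u}=I$, and these two maps are mutually inverse
if $u\neq\emptyset$.
\item If $t$ is a $(k+1)$-vertex and $s\in\Sigma_k$, then
$Y^k_{ts}=W^k_s\otimes Y^{k+1}_t$ and
$$
\iota^k_{ts,u}=(j^k_{su}\otimes I)\,\iota^{k+1}_{t,su},\qquad
\pi^k_{ts,u}=\pi^{k+1}_{t,su}\,(p^k_{su}\otimes I).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
For the $K$-vertex $t_K$ take the space $Y_K$ and the identity maps. Using
(2) as a definition, and descending from the level $K$, we obtain data for
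all $k$-cells contained in $t_KT_{h_K}$, where $k\leq K$. Property (1) is
preserved, since $p^k_vj^k_v=I$ and both maps are identities for
$v\neq\emptyset$. Applied to $t_{K+1}$ and $s=z_K$, rule (2) returns the
data chosen for $t_K$. Thus the definitions for different $K$ agree.
Finally, every cell is contained in some $t_KT_{h_K}$.
\end{proof}

For a state $c=v^\pm$ of $T$ let $H_c$ be a copy of $H_v$, and set
$\cl V=\bigoplus_cH_c$. Let $f\in\cl U(\bfe^k)$ be an arrow from $a$ to
$b$. We define an operator $\widehat f$ on $\cl V$ as follows. For every
$k$-vertex $t$, it maps $H_{ta}$ into $H_{tb}$ by
$$
\pi^k_{t,b}\,(f\otimes I)\,\iota^k_{t,a},
$$
and it vanishes on all other summands. We extend $f\mapsto\widehat f$
linearly to $\cl U(\bfe^k)$ and denote its range by $\cl U_k$.

\begin{definition}
We let $\cl N$ be the algebra of operators on $\cl V$ generated by
$\bigcup_k\cl U_k$. No identity is adjoined.
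\end{definition}

\begin{lemma}\label{refine}
Let $f\in\cl U(\bfe^k)$ be an arrow from $a$ to $b$. For $s\in\Sigma_k$ let
$$
f_s=p^k_{sb}\,(f\otimes I_{W^k_s})\,j^k_{sa}\in\cl U(\bfe^{k+1}),
$$
an arrow from $sa$ to $sb$. Then
$\widehat f=\sum_{s\in\Sigma_k}\widehat{f_s}$. In particular,
$\cl U_k\subseteq\cl U_{k+1}$.
\end{lemma}
\begin{proof}
Write each $k$-vertex as $ts$ and apply Lemma \ref{chart}(2).
\end{proof}

\begin{theorem}\label{thnil}
The algebra $\cl N$ is absolutely nil.
\end{theorem}
\begin{proof}
Fix $k$ and write $h=h_{k+1}$. Let $Z=\sum_if_i\otimes X_i$ be the generic
element of size $k+1$ for $\bfe^k$, and let
$\widehat Z=\sum_i\widehat{f_i}\otimes X_i$. Every element of
$\cl U_k\otimes M_{k+1}(\Lambda)$ is obtained from $\widehat Z$ by
substituting elements of $\Lambda$ for the indeterminates. By Lemmas
\ref{linear} and \ref{refine}, it suffices to prove that $\widehat Z^n=0$
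for $n=2^{2h+2}$.

A step in $T$ is a triple $(t,a,b)$, where $t$ is a $k$-vertex and $a<b$
are states of $T_{h_k}$. It leads from $ta$ to $tb$ and has weight
$\pi^k_{t,b}(Z_{ba}\otimes I)\iota^k_{t,a}$. The component of
$\widehat Z^n$ between two states is the sum of the weights of all walks of
$n$ steps between them.

Call the states of the $(k+1)$-vertices {\it gates}. Each step belongs to
one $(k+1)$-cell, and two consecutive steps which meet at a state that is
not a gate belong to the same one. Hence a walk from a gate to a gate, with
no gate in between, is a copy of a passage inside a single cell $tT_h$. By
Lemma \ref{chart}, the total weight of the passages from $tc$ to $tc'$ in
this cell is
\begin{equation}\label{pass}
\pi^{k+1}_{t,c'}\,\bigl(p^k_{c'}\,P_{c'c}\,j^k_c\otimes I\bigr)\,
\iota^{k+1}_{t,c}.
\end{equation}

Suppose that the two gates have different depths. Then they determine the
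cell, and either $c=\emptyset^-$ and $c'$ is a leaf state, or $c$ is a leaf
state and $c'=\emptyset^+$. In both cases (\ref{pass}) vanishes by Theorem
\ref{compress}. The weight of a step is homogeneous of degree one in the
indeterminates. Therefore the sum also vanishes when it is restricted to
the passages with a prescribed number of steps.

Now group the walks of $n$ steps between two given states according to
which gates they visit and at which times. The total weight of a group is
a product, with one factor for each pair of consecutive gates and factors
for the initial and final parts. By the previous paragraph, this product
is zero if two consecutive gates have different depths.

It remains to consider walks whose gates, if there are any, all have the
same depth. Such a walk either stays in one $(k+1)$-cell, or uses only
$(k+1)$-cells which meet that depth. Consecutive steps have a vertex in
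common, so in either case the walk stays in a copy of $T_{2h}$. This tree
has fewer than $2^{2h+2}$ states, and the states of a walk are strictly
increasing. Hence no such walk has $n$ steps, and $\widehat Z^n=0$.
\end{proof}

\section{the smallest ideal}\label{simple}

Let $L_k$ be the operator on $\cl V$ which maps $H_{t^-}$ identically onto
$H_{t^+}$ for every $k$-vertex $t$, and vanishes on the other summands. By
Lemma \ref{chart}(1), it is the operator associated with the identity arrow
from $\emptyset^-$ to $\emptyset^+$ in $\cl U(\bfe^k)$. Thus
$0\neq L_k\in\cl N$. We write $L=L_0$.

\begin{lemma}\label{some}
Every non-zero ideal $\cl J$ of $\cl N$ contains $L_K$ for some $K$.
\end{lemma}
\begin{proof}
Let $0\neq r\in\cl J$. Then $r$ is a non-commutative polynomial $Q$,
without constant term, in finitely many elements of some $\cl U_k$. Let $d$
be the degree of $Q$. Choose states $a_0,b_0$ of $T$ such that the
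component of $r$ from $H_{a_0}$ to $H_{b_0}$ is not zero. The ends of an
arrow of $\bfe^k$ are at distance at most $2h_k$ in the tree, so $b_0$ is
at distance at most $2dh_k$ from $a_0$.

Choose $K\geq k$ such that all vertices at distance at most $2dh_k$ from
$a_0$ are inner vertices of $t_KT_{h_K}$. Write $a_0=t_Ka$ and $b_0=t_Kb$.
By repeated use of Lemma \ref{refine},
$$
r=Q(\widehat{f_1},\dots,\widehat{f_q}),
$$
where each $f_i\in\cl U(\bfe^K)$ is a sum of arrows whose ends are at
distance at most $2h_k$. Regard the $f_i$ as operators on
$\bigoplus_cE^K_c$, and let $\varphi:E^K_a\rightarrow E^K_b$ be the
corresponding component of $Q(f_1,\dots,f_q)$.

Let $t$ be any $K$-vertex. When $r$ is applied to $H_{ta}$, only inner
states of the cell $tT_{h_K}$ are reached. These states belong to no other
$K$-cell, and at them the maps $\iota^K$ and $\pi^K$ are mutually inverse.
Hence the component of $r$ from $H_{ta}$ to $H_{tb}$ is
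$$
\pi^K_{t,b}\,(\varphi\otimes I)\,\iota^K_{t,a},
$$
and its component from $H_{ta}$ to $H_{t'b}$ is zero for every $K$-vertex
$t'\neq t$. Taking $t=t_K$ shows that $\varphi\neq0$.

Since $E^K_\emptyset$ is finite-dimensional, there are finitely many maps
$g_i:E^K_\emptyset\rightarrow E^K_a$ and
$g_i':E^K_b\rightarrow E^K_\emptyset$ with $\sum_ig_i'\varphi g_i=I$. Regard
$g_i$ as an arrow from $\emptyset^-$ to $a$, and $g_i'$ as an arrow from
$b$ to $\emptyset^+$. Then Lemma \ref{chart}(1) gives
$\sum_i\widehat{g_i'}\,r\,\widehat{g_i}=L_K$.
\end{proof}

\begin{lemma}\label{all}
For every $K$, the ideal of $\cl N$ generated by $L_K$ contains $L$.
\end{lemma}
\begin{proof}
Let $v\in T_{h_K}$ be a vertex which is not a leaf, and choose a leaf $u$
among its descendants. Since $E^K_u\neq0$, there are finitely many maps
$g_{v,i}:E^K_v\rightarrow E^K_u$ and $g'_{v,i}:E^K_u\rightarrow E^K_v$ with
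$\sum_ig'_{v,i}g_{v,i}=I$. Regard them as arrows from $v^-$ to $u^-$ and
from $u^+$ to $v^+$, respectively.

If $t$ is a $K$-vertex, then so is $tu$. By Lemma \ref{chart}(1), the
operator
$$
\sum_i\widehat{g'_{v,i}}\,L_K\,\widehat{g_{v,i}}
$$
maps $H_{tv^-}$ identically onto $H_{tv^+}$ for every $K$-vertex $t$, and
vanishes on the other summands. Every vertex of $T$ is uniquely of the form
$tv$, with $t$ a $K$-vertex and $v$ not a leaf. Summing over $v$ we obtain
$L$.
\end{proof}

We arrive at our principal result.

\begin{theorem}\label{main}
Over every field there is a simple, absolutely nil algebra of countable
dimension. Namely, the ideal $\cl S$ of $\cl N$ generated by $L$ has these
properties.
\end{theorem}
\begin{proof}
The algebra $\cl N$ is countably generated, so $\cl S$ has countable
dimension. It is absolutely nil by Theorem \ref{thnil}. By Lemmas
\ref{some} and \ref{all}, it is contained in every non-zero ideal of
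$\cl N$.

Let $e_1,\dots,e_5$ be a basis of $E^0_\emptyset=\bb F^5$, viewed as maps
$\bb F\rightarrow\bb F^5$, and let $e_1^*,\dots,e_5^*$ be the dual basis.
Let $A_i$, $B$ and $C_i$ be the elements of $\cl U_0$ associated with the
arrows
$$
e_i^*\text{ from }\emptyset^-\text{ to }0^-,\qquad
I\text{ from }0^+\text{ to }1^-,\qquad
e_i\text{ from }1^+\text{ to }\emptyset^+,
$$
respectively. For every vertex $t$, the product $C_iLBLA_i$ acts on
$H_{t^-}$ through the states
$$
t^-,\quad t0^-,\quad t0^+,\quad t1^-,\quad t1^+,\quad t^+,
$$
and there it equals
$\pi^0_{t,\emptyset}(e_ie_i^*\otimes I)\iota^0_{t,\emptyset}$. It vanishes
on $H_{t^+}$. Summing over $i$ we obtain (\ref{rel}). Thus $L\in\cl S^2$,
so $\cl S^2\neq0$, and $\cl S$ is simple by Lemma \ref{heart}.
\end{proof}

\section{elementary operators on $\bfb(\cl H)$}\label{hilbert}

From now on $\bb F=\bb C$.

\begin{theorem}\label{thhilb}
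There are a separable Hilbert space $\cl H$ and a simple algebra
$\cl S\subseteq\bfb(\cl H)$ with the following properties.
\begin{enumerate}
\item Every finite matrix with entries in $\cl S$ is a nilpotent operator.
\item If $X_1,\dots,X_n\in\cl S$ are linearly independent and
$Y_1,\dots,Y_n\in\cl S$, then there is an elementary operator $\Phi$ with
symbols in $\cl S$ such that $\Phi(X_j)=Y_j$ for $j=1,\dots,n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Give the spaces of $\bfe^0$ their usual inner products. In the construction
of Section \ref{nil}, use Hilbert space tensor products, orthogonal
projections $p^k_\emptyset$ and unit vectors $w_i$. Then $\cl V$ is an
inner product space of countable dimension, the maps $\iota^k_{t,u}$ are
isometries, and the maps $\pi^k_{t,u}$ are contractions. Let $\cl H$ be the
completion of $\cl V$.

Let $f$ be an arrow from $a$ to $b$. Then $\widehat f$ is a sum of maps
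$H_{ta}\rightarrow H_{tb}$ of norm at most $\|f\|$. Their domains are
mutually orthogonal, and so are their ranges. Hence
$\|\widehat f\|\leq\|f\|$. Thus $\cl N$ is isomorphic to a subalgebra of
$\bfb(\cl H)$, and Theorem \ref{main} gives a simple algebra $\cl S$
satisfying (1).

By Lemma \ref{heart}, $\cl S$ is a simple module over the algebra $\cl E$
of its elementary operators. By Schur's lemma, the commutant of $\cl E$ is
a division algebra over $\bb C$. Evaluation at a non-zero element embeds it
linearly into $\cl S$, so its dimension is at most countable. A non-scalar
element $\psi$ of the commutant would be transcendental over $\bb C$, and
the uncountably many elements $(\psi-\lambda)^{-1}$, $\lambda\in\bb C$,
would be linearly independent. Hence the commutant is $\bb C$, and (2) is
the conclusion of the Jacobson density theorem \cite[Chapter II]{ja}.
\end{proof}

In particular, an elementary operator on $\bfb(\cl H)$ with symbols in
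$\cl S$ can have any prescribed finite set of complex numbers among its
eigenvalues, although each of its terms $M_{A,B}$ is nilpotent. In the
language of tensor products we have the following.

\begin{corollary}
The tensor product $\cl S\otimes\cl S^{\mathrm{op}}$ of the two absolutely
nil algebras $\cl S$ and $\cl S^{\mathrm{op}}$ is primitive.
\end{corollary}
\begin{proof}
The rule $U\otimes V\mapsto M_{U,V}$ makes $\cl S$ a simple module over
$\cl S\otimes\cl S^{\mathrm{op}}$. We show that this module is faithful.
Suppose that $\sum_iU_iXV_i=0$ for all $X\in\cl S$, where the $U_i$ are
linearly independent. Given $Y\in\cl S$, use Theorem \ref{thhilb}(2) to
find $\Phi=\sum_jM_{P_j,Q_j}$ with $\Phi(U_1)=Y$ and $\Phi(U_i)=0$ for
$i>1$. Then
$$
YXV_1=\sum_jP_j\sum_iU_i(Q_jX)V_i=0\qquad(X\in\cl S).
$$
Hence $\cl SV_1=\cl S^2V_1=0$, and $V_1=0$ by Lemma \ref{heart}. In the
same way all $V_i$ vanish.
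\end{proof}

\begin{corollary}
There is a simple complex Lie algebra of nilpotent operators on a separable
Hilbert space. All its inner derivations are nilpotent.
\end{corollary}
\begin{proof}
Let $\cl L=[\cl S,\cl S]$. If $X\in\cl S$ and $X^n=0$, then
$(\operatorname{ad}X)^{2n-1}=0$. The centre of $\cl S$ is zero, since a
non-zero central element $X$ would satisfy $X\cl S=\cl S$ and so could not
be nilpotent. In particular, $\cl L\neq0$.

Herstein \cite[Chapter 1]{he} proved that, for a simple ring $R$ of
characteristic different from $2$, every proper Lie ideal of $[R,R]$ lies
in the centre of $R$. So $\cl L$ has no proper non-zero ideals. If $\cl L$
were abelian, it would be one-dimensional. The nilpotent maps
$\operatorname{ad}X$, $X\in\cl S$, would then annihilate it, and it would
be central, which is impossible.
\end{proof}

Our last observation is that Theorem \ref{thhilb} is incompatible with any
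decay of singular numbers. We use the following theorem of Shulman
\cite{sh} (see also \cite{st}). If a finite set of operators is contained
in an algebra of compact quasinilpotent operators, and $\mu_n$ is the
largest norm of a product of $n$ of its members, then
$\mu_n^{1/n}\rightarrow0$.

\begin{proposition}
Let $\cl A\subseteq\bfb(\cl H)$ be a simple algebra of quasinilpotent
operators. Then $\inf_ns_n(X)>0$ for every non-zero $X\in\cl A$, where
$s_n(X)$ is the $n$-th singular number of $X$. Thus the singular numbers of
$X$ belong to no Calkin space.
\end{proposition}
\begin{proof}
Otherwise $X$ is compact and, by simplicity, all elements of $\cl A$ are
compact. By Lemma \ref{heart}, $X=\sum_{i=1}^mU_iXV_i$ for some
$U_i,V_i\in\cl A$. Iterating this equation gives
$\|X\|\leq m^n\mu_n^2\|X\|$, where $\mu_n$ refers to the set of all $U_i$
and $V_i$. The right hand side tends to zero, a contradiction.
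\end{proof}

The algebra $\cl S$ is not complete, and cannot be, since a nil Banach
algebra is nilpotent \cite{gr}. Our method does not decide whether a
Jacobson radical Banach algebra can be algebraically simple.

\end{document}
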